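\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\an}{\mathrm{an}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\wt}{\widetilde}

\title[A Frobenius formula for tame covers]{A Frobenius formula for tame covers in positive characteristic and the growth of tame fundamental groups}
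\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $C$ be any smooth projective curve over an algebraically closed field of characteristic $p$, with any nonempty set of marked points, and let $\Gamma$ be any finite group. We prove that the number of tamely ramified $\Gamma$-bundles, weighted at one marked point by an irreducible character of $p$-defect zero, is given by the same formula of Frobenius as in characteristic zero. For $|\Gamma|$ prime to $p$ this is the numerical content of Grothendieck's specialization theorem. We deduce that the tame fundamental group of every affine hyperbolic curve has factorial subgroup growth. In particular, in every characteristic there are at least $(n!)^{1/2-o(1)}$ tame Belyi maps of degree at most $n$.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective connected curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$, let $S\subset C(k)$ be finite and put $U=C\setminus S$. Bundles on $U$ under a finite group $\Gamma$ which are tamely ramified along $S$ are classified by the tame fundamental group $\pi_1^t(U)$. They give rise to essentially finite parabolic bundles in the sense of Nori \cite{Nori}. Olsson, Reppen and Tajakka ask how many essentially finite bundles there are \cite[Question 1.4]{ORT}, and in characteristic zero they bound the dimension of the closure of these bundles in the moduli space. In that case the $\Gamma$-bundles themselves are counted by topology. In characteristic $p$ already this count is unknown once $p$ divides $|\Gamma|$. Knowing it for all $\Gamma$ would determine $\pi_1^t(U)$, for which there is not even a conjectural description when $U$ is hyperbolic (see the introduction of \cite{BBCL}).

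The first purpose of this text is to prove an exact counting formula which holds for all finite groups, all curves and all positions of the branch points. The second is to use it to find the order of growth of the number of tame covers.

\subsection{Counting tame \texorpdfstring{$\Gamma$}{Gamma}-bundles}
Grothendieck proved that tame covers lift to characteristic zero, and that covers whose group has order prime to $p$ have good reduction \cite[XIII]{SGA1}. For other groups some covers have bad reduction, and their number depends on the moduli of $(C,S)$. Several methods give information about them. Raynaud's theta divisors apply to extensions of abelian groups by $p$-groups \cite{Ray82,Tam}. Degeneration produces covers of generic curves \cite{Ste}. The theory of stable reduction of Raynaud, Wewers and Obus \cite{Ray99,Wew,Obus} applies to groups with cyclic Sylow $p$-subgroups, and leads to exact counts in some cases, for instance in degree $p$ \cite{BO}. Bell, Booher, Chen and Liu \cite{BBCL} used moduli of elliptic curves to construct, for $p\geq5$, tame three-point covers with group $S_n$ or $A_n$ for infinitely many $n$.

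An irreducible complex character $\chi$ of $\Gamma$ has \emph{defect zero} if $|\Gamma|/\chi(1)$ is prime to $p$. We show that such a character does not see the covers with bad reduction. If $E$ is tame at $x$, we write $\chi(E,x)$ for the value of $\chi$ on the local monodromy of $E$ at $x$.

\begin{theorem}\label{thm:frobenius}
Let $S=\{x_0,\dots,x_s\}$ with $s\geq 0$. Let $\Gamma$ be a finite group, $\chi$ an irreducible character of defect zero, and $c_1,\dots,c_s$ conjugacy classes of $\Gamma$. Then
\begin{equation}\label{eq:frobenius}
\sum_E\frac{\chi(E,x_0)}{|\Aut E|}=\Big(\frac{|\Gamma|}{\chi(1)}\Big)^{2g-1}\prod_{i=1}^s\frac{|c_i|\,\overline{\chi(c_i)}}{\chi(1)},
\end{equation}
where $E$ runs over the isomorphism classes of tame $\Gamma$-bundles on $U$ with local monodromy in $c_i$ at $x_i$ for $1\leq i\leq s$.
\end{theorem}

If $p\nmid|\Gamma|$, then every irreducible character has defect zero, and one recovers all the counts given by Grothendieck's theorem. The hypothesis on $\chi$ cannot be weakened. Any other irreducible character is nonzero on a class $c_1$ of elements of order divisible by $p$, and for $s=1$ the left side of \eqref{eq:frobenius} is then empty while the right side is not zero.

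The formula contains an existence theorem with prescribed branch points and prescribed ramification.

\begin{corollary}\label{cor:existence}
Suppose that a character of defect zero is nonzero on each of $c_1,\dots,c_s$. Then every pointed curve $(C,x_0,\dots,x_s)$ carries a tame $\Gamma$-bundle with local monodromy in $c_i$ at $x_i$ for $1\le i\le s$. It is connected if no proper subgroup of $\Gamma$ meets all the $c_i$.
\end{corollary}

For a finite group of Lie type in characteristic $p$ the hypothesis holds for arbitrary semisimple classes, by the Steinberg character.

We deduce Theorem \ref{thm:frobenius} from the following key statement about wild ramification.

\begin{theorem}\label{thm:vanishing}
Let $\tau$ be a wildly ramified $\Gamma$-bundle over $k((1/z))$ and let $\chi$ have defect zero. Then $\sum\chi(E,0)=0$, where the sum is over the isomorphism classes of pairs consisting of a $\Gamma$-bundle $E$ on $\Gm$, tame at $0$, and an isomorphism $E|_{k((1/z))}\cong\tau$.
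\end{theorem}

Such bundles are the tails of the stable reduction of a cover, in the sense of Raynaud \cite{Ray99}, and exchanging tails by patching is familiar from that work and from \cite{Wew}. We do not classify them. Instead, we use that $\chi$ defines a $p$-integral idempotent to replace the point $0$ by a cluster of many generic points, and we move the cluster towards $0$ and towards $\infty$. This shows that the ideal generated by all the sums in Theorem \ref{thm:vanishing}, in a suitable discrete valuation ring, is proper and is contained in its own square.

\subsection{Growth of tame fundamental groups}
Taking all the symmetric groups together leads to the following form of the question in \cite{ORT}.

\begin{question}
How many connected tame covers of degree at most $n$ does $U$ have?
\end{question}

Up to a factor of at most $n$, this is the number $s_n(U)$ of open subgroups of index at most $n$ in $\pi_1^t(U)$. For hyperbolic $U$, the pro-$\ell$ quotients show that $s_n(U)$ grows at least exponentially. For the generic curve, every finite group with $g$ generators is the group of an \'etale cover \cite{Ste}, which gives factorial growth if $g\ge2$. That argument needs a degeneration of the curve. For curves over $\Fp$, and in particular for $\PP^1\setminus\{0,1,\infty\}$, we know of no earlier superexponential lower bound.

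\begin{theorem}\label{thm:growth}
Suppose that $S\neq\emptyset$ and that $h=2g-2+|S|$ is positive. Then, as $n\to\infty$,
\[
(n!)^{h/2-o(1)}\leq s_n(U)\leq (n!)^{h+o(1)}.
\]
\end{theorem}

Thus $\log s_n(U)$ has exact order $n\log n$, as in characteristic zero. Since tame covers lift, at least $(n!)^{1/2-o(1)}$ Belyi maps of degree at most $n$ over $\overline{\mathbb Q}$ have good reduction at any given finite place.

\begin{remark}
The upper bound is the one from characteristic zero, and we do not determine the true exponent between $h/2$ and $h$. The point $x_0$ is essential to the method, so we obtain no lower bound for $S=\emptyset$.
\end{remark}

\subsection{Outline}
Section \ref{sec:notation} fixes notation. Section \ref{sec:formula} concerns the Frobenius formula: in Sections \ref{sec:different} and \ref{sec:patching} we cut and paste bundles on Berkovich curves, and in Section \ref{sec:vanishing} we prove Theorems \ref{thm:vanishing} and \ref{thm:frobenius}. Section \ref{sec:growth} contains the proof of Theorem \ref{thm:growth}. Appendix \ref{appendix} proves a divisibility statement for covers with bad reduction that is used in Section \ref{sec:vanishing}.

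\section{Notation}\label{sec:notation}

We fix a finite group $\Gamma$ and, except in Section \ref{sec:growth}, a character $\chi$ of defect zero. An element is \emph{$p$-regular} if its order is prime to $p$, and $Z(\gamma)$ is the centralizer of $\gamma$. Let $R$ be the localization of $\mathbb Z[\exp(2\pi i/|\Gamma|)]$ at a prime above $p$, and let $\fp$ be its maximal ideal. Put $e(\gamma)=\chi(1)\chi(\gamma)/|\Gamma|$. Then $e$ vanishes outside the $p$-regular elements \cite[Theorem 8.17]{Isaacs}, and
\begin{equation}\label{eq:e}
e(\gamma)\in|Z(\gamma)|\,R,\qquad \sum_{\gamma_1\cdots\gamma_r=\gamma}e(\gamma_1)\cdots e(\gamma_r)=e(\gamma)\quad(r\geq1).
\end{equation}
The first relation holds because $|\Gamma|\chi(\gamma)/(|Z(\gamma)|\chi(1))$ is an algebraic integer. The second says that $\sum e(\gamma)\gamma$ is an idempotent.

A \emph{bundle} is a $\Gamma$-torsor, not necessarily connected. We identify a bundle on a punctured curve with the finite cover obtained by normalization. Fix compatible primitive roots of unity $\zeta_m\in\Fp$ for $p\nmid m$, and use their Teichm\"uller lifts in valued fields of residue characteristic $p$. For $\gamma$ of order $m$ prime to $p$ and a coordinate $w$, the \emph{Kummer bundle} $\kappa_\gamma$ is induced from the $\mu_m$-torsor $w^{1/m}$ by $\zeta_m\mapsto\gamma$. Its automorphism group is $Z(\gamma)$. We say that $E$ is \emph{tame at $x$ with local monodromy $\gamma$} if it is isomorphic to $\kappa_\gamma$ on the formal punctured disc at $x$. So also in characteristic zero, tame means that the ramification index is prime to $p$.

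Let $X$ be a smooth projective connected curve over an algebraically closed field $F$, with a base point $\infty$. Let $\tau$ be a bundle on the formal punctured disc at $\infty$, and let $S\subset X(F)\setminus\{\infty\}$ be finite. We denote by $\cH(\tau;S)$ the set of isomorphism classes of bundles on $X\setminus(S\cup\{\infty\})$ which are tame along $S$ and are equipped with a \emph{framing}, that is, an isomorphism with $\tau$ at $\infty$. Framed bundles have no nontrivial automorphisms. Unless stated otherwise, $X$ is $\PP^1$ with coordinate $z$, and we put
\[
W(\tau;S)=\sum_{E\in\cH(\tau;S)}\ \prod_{x\in S}e(E,x)\in R,\qquad W(\tau)=W(\tau;\{0\}).
\]
If $F((t))$ is a component of $\tau$, of degree $n$ over $F((1/z))$, write $dz/z=t^j\cdot(\text{unit})\cdot dt/t$ and put $\sigma(\tau)=j/n$. This number lies in $\frac1{|\Gamma|}\mathbb Z_{\geq0}$. In characteristic $p$ it is positive exactly when $\tau$ is wild.

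\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item The set $\cH(\tau;S)$ is finite, and is unchanged if $F$ is replaced by an algebraically closed extension.
\item For every $\sigma>0$ there is an integer $D=D(\Gamma,\sigma)$ such that, in characteristic $p$, every $\tau$ with $\sigma(\tau)\le\sigma$ is defined over $F_0((1/z))$ for an algebraically closed subfield $F_0\subset F$ of transcendence degree at most $D$ over $\mathbb F_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a connected Galois cover $Y\to X$ which splits $\tau$ at $\infty$ and whose ramification indices over $S$ are divisible by the prime-to-$p$ part of $|\Gamma|$. Every element of $\cH(\tau;S)$ comes from an equivariant \'etale bundle on the projective curve $Y$. The group $\pi_1(Y)$ is finitely generated and invariant under extension of $F$ \cite[X]{SGA1}, and the set of framings of a given bundle is finite and invariant as well. This proves (1).

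A component of $\tau$ is defined by an Eisenstein polynomial of degree $n\le|\Gamma|$ with different exponent $j+n-1\leq(\sigma+1)|\Gamma|$. By Krasner's lemma we may truncate its coefficients to polynomials in $1/z$ of bounded degree. This proves (2).
\end{proof}

In particular, $W(\tau;S)$ has the same value for all sets $S$ of $r$ elements of an extension of $F$ which are algebraically independent over $F$. We denote this value by $W_r(\tau)$.

\section{The Frobenius formula}\label{sec:formula}

\subsection{The different function}\label{sec:different}
Let $K$ be a complete, nontrivially valued, algebraically closed field with valuation ring $K^\circ$ and residue field $\wt K$ of characteristic $p$. We write $\eta_{a,\rho}$ for the point of the Berkovich line given by the disc $|z-a|\leq\rho$, and $\eta_\rho=\eta_{0,\rho}$. We use the following standard facts.

Finite analytic covers of a projective curve are algebraic. Bundles on the germ of a curve at a point $\eta$ are equivalent to bundles over the completed residue field of $\eta$ \cite[Theorem 3.4.1]{Ber}. An isomorphism of covers on the formal punctured disc at a $K$-point converges on some punctured disc. A point $\eta$ of type 2 has a residual curve over $\wt K$, whose closed points correspond to the \emph{branches} at $\eta$, that is, the germs of open annuli ending at $\eta$. Under a finite morphism, the local degree at a point of type 2 is the degree of the map of residual curves, and the degree on a branch is the ramification index of this map at the corresponding point (see \cite[\S4]{ABBR} and \cite[\S3]{CTT}).

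\begin{definition}
A bundle $E$ is \emph{good} at a point $\eta$ of type 2 if the maps of residual curves above $\eta$ are separable, and \emph{bad} otherwise.
\end{definition}

Germs of good bundles at $\eta$ are equivalent, by reduction $E\mapsto\wt E$, to bundles over the function field of the residual curve. A product of good bundles is good.

Let $d_E\geq0$ be minus the logarithm of the different function of Cohen, Temkin and Trushin \cite{CTT}. Since $E$ is a torsor, we can regard it as a function on the base. Given a coordinate $z$, we write $d_E(u)$ for its value at $\eta_\rho$, where $u=\log\rho$. This function is continuous and piecewise linear, with break points in $\log|K^\times|$ \cite[\S4]{CTT}. Let $y$ lie above a point $\eta_\rho$ of type 2, and let $f$ be a function with $|f(y)|=1$ whose reduction is a separating variable on the residual curve of $y$. Then \cite[\S2.4]{CTT}
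\begin{equation}\label{eq:d}
d_E(\log\rho)=\log\big(\rho\,|(df/dz)(y)|\big).
\end{equation}
So $d_E$ vanishes at a point of type 2 exactly when $E$ is good there. Finally, if $E$ is \'etale over the annulus $\alpha<\log|z|<\beta$, with $\alpha,\beta\in\log|K^\times|$, then the genus formula for wide open domains \cite[\S6]{CTT} reads
\begin{equation}\label{eq:RH}
|\Gamma|\big(d_E'(\beta^-)-d_E'(\alpha^+)\big)=\sum_V\big(2g(V)-2+\#\{\text{ends of }V\}\big),
\end{equation}
where $V$ runs over the connected components of the preimage of the annulus. The convexity which follows from it goes back to L\"utkebohmert \cite{Lut} and Ramero \cite{Ram}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $E$ is \'etale over an annulus, then $d_E$ is convex on the corresponding interval.
\item If $E$ and $E'$ are \'etale over an annulus and $d_{E\times E'}$ is linear there, then an isomorphism $E\cong E'$ near one end extends uniquely to the annulus.
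\item If $E$ is good at $\eta_\rho$, then the right derivative of $d_E$ at $\log\rho$ is $\sigma(\tau)$, where $\tau$ is the restriction of $\wt E$ at $\infty$. The left derivative is zero if and only if $\wt E$ is tame at $0$.
\item If $E$ and $E'$ are good at $\eta$, then isomorphisms $E\cong E'$ on a branch at $\eta$ correspond, compatibly with composition, to isomorphisms $\wt E\cong\wt E'$ on the formal punctured disc at the corresponding point of the residual curve.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $V$ in \eqref{eq:RH} has at least one end above each end of the annulus, which gives (1). In (2), formula \eqref{eq:RH} for the $\Gamma\times\Gamma$-torsor $E\times E'$ shows that each of its components has exactly one end above each end. The same then holds for its quotient $\Isom(E,E')$, so a section near one end lies on a component of degree one.

For (3), lift a uniformizer at a point of the residual curve above $\infty$ to a function $t$. On the corresponding branch $t$ is a coordinate, $|z|=\rho|t|^{-n}$, and $(dz/z)/(dt/t)$ has absolute value $|t|^j$. So the slope is $j/n$ by \eqref{eq:d}. The computation at $0$ is the same.

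For (4), the cover $\Isom(E,E')$ has reduction $\Isom(\wt E,\wt E')$. Its sections over a branch are the branches of degree one above it. These correspond to the unramified points of the reduction above the given point.
\end{proof}

If $X$ is a smooth projective curve over $K$ with a smooth model, we denote by $\eta\in X^{\an}$ the point whose residual curve is the special fibre $\wt X$. For $X=\PP^1$ we take $\eta=\eta_1$. The complement of $\eta$ is the disjoint union of the open residue discs.

By the theorem of Katz and Gabber \cite[Theorem 1.4.1]{Katz}, every bundle $\tau$ over $k((1/z))$ extends to a bundle on $\Gm$ over $k$. We choose such an extension $T_\tau$.

\begin{lemma}\label{lem:disc}
\begin{enumerate}
\item Let $E$ be good at $\eta$. Suppose that on a residue disc it is \'etale away from one point, where it is tame with local monodromy $\gamma$ (possibly $\gamma=1$). Then every formal isomorphism $E\cong\kappa_\gamma$ at this point extends to the whole disc, and $\wt E$ is tame with local monodromy $\gamma$ at the corresponding point of $\wt X$.
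\item Let $k\subset K$ be trivially valued, let $\tau$ be a bundle over $k((1/z))$, and let $E\in\cH(\tau;S)$ with $S\subset K$. Then $d_E(u)=\sigma(\tau)u$ for large $u$. If $S\subset K^\circ$ and $E$ is good at $\eta_1$, then the framing extends to an isomorphism $E\cong T_\tau$ on $|z|>1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with (2). Put $T=T_\tau$ and $\sigma=\sigma(\tau)$. Over $K$ the bundle $T$ is good at $\eta_1$ and is its own reduction. So $d_T$ is convex on $[0,\infty)$, vanishes at $0$ and has initial slope $\sigma$. Its slope for large $u$ is also $\sigma$, by \eqref{eq:d}. Hence $d_T(u)=\sigma u$ for $u\geq0$. Near $\infty$ the framing identifies $E$ with $T$, and $E\times T$ with a disjoint union of copies of $T$. Thus $d_E(u)=d_{E\times T}(u)=\sigma u$ for large $u$. Under the additional hypotheses, $d_{E\times T}$ is convex on $[0,\infty)$ and vanishes at $0$, so it is linear. Now apply Lemma \ref{lem:basic}(2).

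The same argument with $T=\kappa_\gamma$ and $\sigma=0$ proves the first assertion of (1). Here we form $\kappa_\gamma$ with a rational function which reduces to a uniformizer on $\wt X$. The second assertion follows from Lemma \ref{lem:basic}(4).
\end{proof}

\subsection{Patching}\label{sec:patching}
The following lemma is a version of Grothendieck's lifting theorem in which no condition is imposed at some of the points of $\wt X$.

\begin{lemma}\label{lem:lift}
Let $B\subset\wt X(\wt K)$ be finite, and let $X_B$ be the complement in $X^{\an}$ of the residue discs of $B$. Let $S$ be a finite set of $K$-points of $X_B$ with distinct reductions. Reduction is an equivalence, preserving local monodromies, between
\begin{itemize}
\item germs along $X_B$ of bundles that are good at $\eta$, tame along $S$ and \'etale elsewhere, and
\item bundles on $\wt X\setminus(\wt S\cup B)$ that are tame along $\wt S$.
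\end{itemize}
\end{lemma}
\begin{proof}
The functor is well defined by Lemma \ref{lem:disc}(1). A neighbourhood of $\eta$ contains all but finitely many residue discs, and a boundary annulus of each of the others. An isomorphism of reductions lifts uniquely to such a neighbourhood. It extends over the remaining discs of $X_B$ because both bundles are Kummer on them. Conversely, a bundle on $\wt X\setminus(\wt S\cup B)$ lifts to a neighbourhood of $\eta$. By Lemma \ref{lem:basic}(4) the lift is Kummer on the branch of each remaining disc of $X_B$, and it is trivial there if the disc does not meet $S$. We extend it over these discs by Kummer bundles.
\end{proof}

\begin{corollary}\label{cor:special}
Let $S\subset K^\circ$ have distinct reductions. Suppose that $\tau$ is Kummer, or is defined over a trivially valued algebraically closed subfield of $K$. Then the bundles which are good at $\eta_1$ contribute $W(\tau;\wt S)$ to $W(\tau;S)$.
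\end{corollary}
\begin{proof}
By Lemma \ref{lem:disc}, the framing identifies such a bundle with $\kappa_\gamma$, respectively $T_\tau$, on $|z|>1$. So the bundle amounts to a good germ along $|z|\leq1$ together with a gluing on the outward branch. Apply Lemmas \ref{lem:lift} and \ref{lem:basic}(4).
\end{proof}

Let $\fw\subset R$ be the ideal generated by the elements $W(\tau)$, for all algebraically closed fields $k$ of characteristic $p$ and all wild bundles $\tau$ over $k((1/z))$. Theorem \ref{thm:vanishing} says that $\fw=0$.

\begin{lemma}\label{lem:tails}
Let $X$ have a smooth model, and let the points of $S\cup\{\infty\}\subset X(K)$ have distinct reductions. For $x\in S$ let $f_x$ be an $R$-valued class function, and suppose that $f_x=e$ for $j$ of the points. Then, for every $\tau$,
\[
\sum_{\substack{E\in\cH(\tau;S)\\ E\text{ bad at }\eta}}\ \prod_{x\in S}f_x(E,x)\in\fw^j.
\]
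\end{lemma}
\begin{proof}
Let $x$ be one of the $j$ points, and let $w$ be a coordinate on its residue disc which vanishes at $x$. If $E$ is bad at $\eta$, then $d_E$ is convex on $(-\infty,0]$, zero near $-\infty$ and positive at $0$. Let $\rho_x<1$ be the largest radius at which it vanishes. Then $\rho_x\in|K^\times|$ and $E$ is good at $\eta_{x,\rho_x}$. By Lemma \ref{lem:basic}(3), the restriction $\tau_x$ at $\infty$ of its reduction there is wild.

Partition the bad bundles according to the $j$ radii $\rho_x$ and the framed restriction to the complement of the $j$ closed discs $|w|\leq\rho_x$. This complement is connected, so the framed restriction has no automorphisms. The members of one part are therefore given by independent choices, for each of the $j$ points, of a germ along $|w|\leq\rho_x$ which is good at $\eta_{x,\rho_x}$ and tame at $x$, together with a gluing on the outward branch. Every such choice gives an algebraic bundle which is bad at $\eta$ and has the same radii. By Lemmas \ref{lem:lift} and \ref{lem:basic}(4), the choices at $x$ correspond to $\cH(\tau_x;\{0\})$. So the part contributes a multiple of $\prod_xW(\tau_x)$.
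\end{proof}

We need a second property of bad bundles. The absolute value on $K_0(a_1,\dots,a_n)$ below is the Gauss norm, so that the $a_i$ have algebraically independent reductions.

\begin{proposition}\label{prop:divisible}
Let $K_0$ be a nontrivially valued algebraically closed field of residue characteristic $p$, and let $K$ be the completed algebraic closure of $F=K_0(a_1,\dots,a_n)$. Let $P$ be the group of isometric automorphisms of $K$ over $F$ which act trivially on $\wt K$. Let $b_1,\dots,b_D\in K^\circ$ be separable algebraic over $F$ and fixed by $P$, where $D\ge0$, and suppose that the elements of $S=\{a_1,\dots,a_n,b_1,\dots,b_D\}$ have distinct reductions. Let $\tau$ be a bundle over $K_0((1/z))$.

If $n>(D+1)|\Gamma|$, then the bundles which are bad at $\eta_1$ contribute an element of $\fp$ to $W(\tau;S)$.
\end{proposition}

The proof is an estimate of radii of convergence which is independent of the rest of this section, and we give it in Appendix \ref{appendix}.

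\subsection{The vanishing theorem}\label{sec:vanishing}
Put $\fa=\fp\cap\fw^2$. By Lemma \ref{lem:tails}, the contribution of the bad bundles in Proposition \ref{prop:divisible} lies in $\fa$. We use this repeatedly.

\begin{lemma}\label{lem:generic}
Let $k$ be algebraically closed of characteristic $p$, let $\tau$ be a wild bundle over $k((1/z))$, and let $r>|\Gamma|$.
\begin{enumerate}
\item For $p$-regular $\gamma$ we have $W_r(\kappa_\gamma)\equiv e(\gamma)\pmod\fa$, where $\kappa_\gamma$ is formed over $k$ with the coordinate $z$.
\item We have $W_r(\tau)\in\fa$.
\item Let $S$ be a set of $r$ elements in an extension of $k$, and suppose that $k(S)$ has transcendence degree at least $r-D$ over $k$. If $r-D>(D+1)|\Gamma|$, then $W(\tau;S)\in\fa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Proposition \ref{prop:divisible} with $K_0=\overline{\mathbb Q}_p$ and $S=\{a_1,\dots,a_r\}$. By the Riemann existence theorem, $\cH(\kappa_\gamma;S)$ is the set of $r$-tuples of $p$-regular elements with product $\gamma$. Since $e$ vanishes on the other elements, \eqref{eq:e} gives $W(\kappa_\gamma;S)=e(\gamma)$. The bad bundles contribute an element of $\fa$. By Corollary \ref{cor:special}, the good ones contribute the number $W_r(\kappa_\gamma)$ of characteristic $p$.

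(2) Let $K_0$ be the algebraic closure of $k(t)$ with a $t$-adic absolute value, let $K$ be as in Proposition \ref{prop:divisible} with $n=r$, and take $S=\{a_1/t,\dots,a_r/t\}$. Put $u_0=-\log|t|>0$. For $E\in\cH(\tau;S)$ the function $d_E$ is convex on $[u_0,\infty)$ and equals $\sigma(\tau)u$ for large $u$. Hence $d_E(u_0)\geq\sigma(\tau)u_0>0$. So every $E$ is bad at $\eta_{1/|t|}$, and we apply the proposition in the coordinate $tz$.

(3) As $k$ is perfect, $S$ contains a separating transcendence basis $a_1,\dots,a_n$ of $k(S)$ over $k$. After decreasing $D$, we may write the other elements as $b_1,\dots,b_D$. Let $K_0$ be the algebraic closure of $k(c_1,\dots,c_D,t)$ with a $t$-adic absolute value, where the $c_j$ are new variables. Form $K$ as in Proposition \ref{prop:divisible}, and embed $k(S)$ in it over $k(a_1,\dots,a_n)$. The algebraic closure of $k(S)$ in $K$ is trivially valued, so $P$ fixes it pointwise. Therefore the proposition applies to
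\[
S'=\{a_1,\dots,a_n,\ b_1+tc_1,\dots,b_D+tc_D\}.
\]
With Corollary \ref{cor:special} it gives $W(\tau;S')\equiv W(\tau;S)\pmod\fa$. But $S'$ is algebraically independent over $k$, so $W(\tau;S')=W_r(\tau)$, which lies in $\fa$ by (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We prove that $W(\tau)\in\fa$ for every wild $\tau$. This gives $\fw\subset\fp\cap\fw^2$, and so $\fw=0$ because $R$ is a discrete valuation ring. We use induction on $\sigma=\sigma(\tau)\in\frac1{|\Gamma|}\mathbb Z_{>0}$, for all fields $k$ at once.

Let $D=D(\Gamma,\sigma)$ be as in Lemma \ref{lem:rigid}, and choose $r$ with $r-D>(D+1)|\Gamma|$. Take $K$ as in the proof of Lemma \ref{lem:generic}(2), but now let $S=\{ta_1,\dots,ta_r\}$. Then $W(\tau;S)=W_r(\tau)\in\fa$. The bundles which are bad at $\eta_{|t|}$ contribute an element of $\fa$, as we see in the coordinate $z/t$. Hence the bundles which are good at $\eta_{|t|}$ also contribute an element of $\fa$. We show that their contribution is congruent to $W(\tau)$.

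Let $E$ be such a bundle. The function $d_E$ is convex on $[\log|t|,\infty)$, vanishes at $\log|t|$, and equals $\sigma u$ for large $u$. Let $\rho\geq|t|$ be the largest radius at which it vanishes, and let $\tau'$ be the restriction at $\infty$ of the reduction of $E$ at $\eta_\rho$. By convexity and Lemma \ref{lem:basic}(3),
\[
\rho\leq1,\qquad\sigma(\tau')>0,\qquad\text{and}\qquad\sigma(\tau')<\sigma\ \text{ if }\rho<1.
\]
Partition the bundles according to $\rho$ and the framed restriction to $|z|>\rho$. The members of one part are given by all the germs along $|z|\leq\rho$ which are tame along $S$ and good at both $\eta_\rho$ and $\eta_{|t|}$, together with a gluing on the outward branch.

Suppose first that $\rho=|t|$. By Lemmas \ref{lem:lift} and \ref{lem:basic}(4), the part contributes $W(\tau';\{\wt a_1,\dots,\wt a_r\})$. The bundle $\tau'$ may depend on the $\wt a_i$. However, by Lemma \ref{lem:rigid}(2) it is defined over an algebraically closed field $k'$ with $k\subset k'\subset\wt K$, of transcendence degree at most $D$ over $k$. Over $k'$ the $\wt a_i$ have transcendence degree at least $r-D$. So the contribution lies in $\fa$ by Lemma \ref{lem:generic}(3).

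Suppose now that $\rho>|t|$. Then $d_E$ vanishes on $[\log|t|,\log\rho]$, so the reduction at $\eta_\rho$ is tame at $0$. By Lemma \ref{lem:lift} with $B=\{0,\infty\}$, the germ along $|z|=\rho$ with its gluing amounts to an element of $\cH(\tau';\{0\})$. Fix such an element, with local monodromy $\gamma$ at $0$, and fix an isomorphism with $\kappa_\gamma$ on the inward branch. The bundle $E\times\kappa_\gamma$ is good at both ends of the annulus $|t|<|z|<\rho$, so by Lemma \ref{lem:basic} the isomorphism extends over this annulus. The remaining choices, along $|z|\leq|t|$, therefore correspond to $\cH(\kappa_\gamma;\{\wt a_1,\dots,\wt a_r\})$. Their total weight is $W_r(\kappa_\gamma)$, which is congruent to $e(\gamma)$ by Lemma \ref{lem:generic}(1). Summing over $\cH(\tau';\{0\})$, we find that the part contributes $W(\tau')$ modulo $\fa$.

If $|t|<\rho<1$, then $W(\tau')\in\fa$ by induction. If $\rho=1$, then by Lemma \ref{lem:disc}(2) the only possible framed restriction to $|z|>1$ is $T_\tau$. The preceding computation applies to this one, possibly empty, part with $\tau'=\tau$. So the total contribution is congruent to $W(\tau)$, as claimed.
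\end{proof}

\begin{example}
Let $p=5$ and $\Gamma=S_5$, let $\chi(1)=5$, and let $\tau$ be given by $v^5-v=z$. There are six framed extensions. One is the Artin--Schreier cover itself, which contributes $\chi(1)=5$. The others are the five framings of a suitable multiple of the function $xy$ on the elliptic curve $y^2=x^3+x$. Its local monodromy at $0$ is a $3$-cycle, so each of them contributes $-1$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:frobenius}]
If some $c_i$ is not $p$-regular, both sides vanish, so assume that they all are. Choose a point $\infty\in U(k)$ and lift $(C,S,\infty)$ to the Witt vectors of $k$. Let $K$ be the completed algebraic closure of their fraction field, and let $X$ be the lifted curve over $K$. For the trivial bundle $\tau$ at $\infty$, let $\Sigma$ be the sum of $\chi(E,x_0)$ over those $E\in\cH(\tau;S)$ which have local monodromy in $c_i$ at $x_i$ for $i\geq1$.

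The bundles which are bad at $\eta$ contribute zero to $\Sigma$, by Lemma \ref{lem:tails} and Theorem \ref{thm:vanishing}. By Lemma \ref{lem:lift} with $B=\emptyset$, the good ones contribute $|\Gamma|$ times the left side of \eqref{eq:frobenius}.

On the other hand, $\chi$ vanishes outside the $p$-regular elements, so the tameness condition at $x_0$ can be dropped. The Riemann existence theorem then gives
\[
\Sigma=\sum_{\alpha_j,\beta_j\in\Gamma}\ \sum_{\gamma_i\in c_i}\overline\chi\big(\gamma_1\cdots\gamma_s\,[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\big).
\]
In the representation with character $\overline\chi$, the sum of the elements of $c_i$ acts as the scalar $|c_i|\overline{\chi(c_i)}/\chi(1)$, and $\sum_{\alpha,\beta}[\alpha,\beta]$ acts as $(|\Gamma|/\chi(1))^2$. So $\Sigma$ is $|\Gamma|$ times the right side of \eqref{eq:frobenius}.
\end{proof}

Corollary \ref{cor:existence} follows, since its hypothesis makes the right side of \eqref{eq:frobenius} nonzero.

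\section{Growth of tame fundamental groups}\label{sec:growth}

Theorem \ref{thm:frobenius} counts bundles which need not be connected. We first find characters of symmetric groups for which connectedness can be forced by three local monodromies.

\subsection{A family of \texorpdfstring{$p$}{p}-cores}
We recall some facts from \cite[\S2.7]{JK}. A partition $\lambda$ of $m$ with $q$ parts is determined by the set $\beta=\{\lambda_i+q-i\}$. It is a $p$-core if $b-p\in\beta$ whenever $b\in\beta$ and $b\geq p$. In that case no hook length is divisible by $p$, so the character $\chi_\lambda$ of $S_m$ has defect zero. The $a$-core of $\lambda$ is empty if and only if $\beta$ and $\{0,\dots,q-1\}$ have equally many elements in each residue class modulo $a$. In that case $\chi_\lambda$ is nonzero on the class $c(a)$ of permutations all of whose cycles have length $a$. Indeed, by a theorem of Littlewood all terms of the Murnaghan--Nakayama rule then have the same sign (see also \cite[Theorem 4.6]{AF}).

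\begin{lemma}\label{lem:cores}
Let $q\equiv1\pmod{2p(p-1)}$ and $m=(p-1)q(q+1)/2$. Then $S_m$ has a character of defect zero which is nonzero on the three classes $c(p-1)$, $c(q)$ and $c((q+1)/2)$. Every subgroup of $S_m$ which meets these three classes is transitive.
\end{lemma}
\begin{proof}
Let $\lambda$ have the parts $(p-1)j$ for $1\leq j\leq q$. Then $\beta=\{pj-1:1\leq j\leq q\}$, so $\lambda$ is a $p$-core. The numbers $q$ and $(q+1)/2$ are congruent to $1$ modulo $p(p-1)$.

We compare $\beta$ with $\{0,\dots,q-1\}$. Modulo $p-1$ we have $pj-1\equiv j-1$. Modulo $q$ both sets are complete systems of residues. Modulo $(q+1)/2$, both sets meet every residue class twice once we adjoin $-1$ to them. So the three cores are empty.

An orbit of a subgroup which meets $c(a)$ has size divisible by $a$. The three values of $a$ are pairwise coprime and have product $m$, which proves the last assertion.
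\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}
By \cite[XIII, Corollaire 2.12]{SGA1}, the group $\pi_1^t(U)$ is generated by $h+1$ elements, and its maximal pro-$\ell$ quotient is free of rank $h+1$ for $\ell\neq p$. So it has at most $(n!)^{h+1}/(n-1)!$ open subgroups of index $n$, which gives the upper bound.

For the lower bound, let $U'\to U$ be the connected cover with group $(\mathbb Z/\ell^j)^{h+1}$, where $j\geq2$, and let $N$ be its degree. The inertia groups are cyclic, so $U'$ has at least $\ell^{jh}\geq4$ punctures. If $U'$ has genus $g'$ and $s+1$ punctures, then $s\ge3$ and $2g'-1+s=Nh\geq4$.

Let $q$, $m$ and $\chi$ be as in Lemma \ref{lem:cores}, and put $H=m!/\chi(1)$. Since $\chi(1)^2\leq m!$, we have $\chi(1)\leq\sqrt{m!}\leq H$. Apply Theorem \ref{thm:frobenius} to $U'$ and $S_m$. For $c_1,c_2,c_3$ take the classes in the lemma, and put $c_i=c(q)$ for $i>3$. Each factor $|c_i|\chi(c_i)/\chi(1)$ is a nonzero integer. The centralizer of an element of $c(q)$ has order $q^{m/q}(m/q)!\leq m^{m/q}$, so for $i>3$ the factor has absolute value at least $Hm^{-m/q}$. Each term on the left of \eqref{eq:frobenius} has absolute value at most $\chi(1)$. Hence the number of bundles is at least
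\[
\frac{H^{2g'-1}\,(Hm^{-m/q})^{s-3}}{\chi(1)}\geq(m!)^{(Nh-4)/2-o(1)},
\]
where $N$ is fixed and $q\to\infty$.

By Lemma \ref{lem:cores}, all these bundles correspond to connected covers of $U'$ of degree $m$. They give distinct open subgroups of index $Nm$ in $\pi_1^t(U)$. Given $n$, take the largest admissible $m$ with $Nm\leq n$. As $q$ runs through an arithmetic progression, $Nm/n\to1$. Therefore
\[
\liminf_{n\to\infty}\frac{\log s_n(U)}{\log n!}\geq\frac{Nh-4}{2N}=\frac h2-\frac2N .
\]
Letting $j\to\infty$ finishes the proof.\qed

\appendix
\section{}\label{appendix}

This appendix contains the proof of Proposition \ref{prop:divisible}. We count fixed points of a $p$-group, as in the theory of the Brauer homomorphism. We exclude the fixed points by estimating Taylor series at a generic point, in the manner of Dwork (see \cite{DGS}). We begin with an elementary estimate.

\begin{lemma}\label{lem:BW}
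Let $a_1,\dots,a_n\in K^\circ$ have distinct reductions, and let $0<\rho<1$. Suppose that $c\in K[z]$ has degree at most $N$ and that $|c|\leq1$ on each disc $|z-a_j|<\rho$. Then $|c(\eta_{a_1,s})|\leq(s/\rho)^{N/n}$ for $\rho\leq s\leq1$.
\end{lemma}
\begin{proof}
Put $Q=\prod(z-a_j)$ and write $c=\sum_{i\leq N/n}c_iQ^i$ with $\deg c_i<n$. By Lagrange interpolation, the Gauss norm $|c_i|$ equals $\max_j|c_i(a_j)|$. Let $\mu=\max_i|c_i|\rho^i$. On the $j$th disc, $Q$ is a coordinate with $|Q|=|z-a_j|$, and $c$ differs from $\sum_ic_i(a_j)Q^i$ by at most $\rho\mu$. So the supremum of $|c|$ on one of the discs is $\mu$, and $\mu\leq1$. It remains to note that $|Q(\eta_{a_1,s})|=s$.
\end{proof}

\subsection{Reduction to fixed points}
We use the notation of Proposition \ref{prop:divisible}. The group $P$ is the inertia group of $F$. It is a pro-$p$ group, because $|F^\times|$ is divisible. It acts continuously on the finite set $\cH(\tau;S)$, and it preserves local monodromies and badness at $\eta_1$. So modulo $\fp$ only the fixed points contribute. By \eqref{eq:e}, a bundle has weight in $\fp$ unless its local monodromies $\gamma_j$ at the $a_j$ satisfy
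\begin{equation}\label{eq:centralizer}
p\nmid|Z(\gamma_j)|\qquad(1\leq j\leq n).
\end{equation}
We assume that a framed bundle $E$ is fixed by $P$, is bad at $\eta_1$ and satisfies \eqref{eq:centralizer}, and we prove that $n\leq(D+1)|\Gamma|$. This proves the proposition.

Let $\rho_j<1$ be the largest radius such that $d_E$ vanishes at $\eta_{a_j,\rho_j}$ in the residue disc of $a_j$, as in the proof of Lemma \ref{lem:tails}. Renumber so that $\rho=\rho_1$ is the smallest of these radii, and put $x=a_1$. By Lemma \ref{lem:basic},
\begin{equation}\label{eq:lower}
d_E(\eta_{x,s})\geq\frac1{|\Gamma|}\log(s/\rho)\qquad(\rho\leq s\leq1).
\end{equation}

Let $K_1$ be the algebraic closure of $K_0(a_2,\dots,a_n)$ in $K$, and let $P_1\subset P$ be the subgroup fixing $K_1$. Let $L$ be the fixed field of $P_1$ in the separable closure of $K_1(x)$. Then $S\subset L$. Since $E$ is fixed by $P_1$ and has no framed automorphisms, it descends to $L$ together with its framing. The pro-$p$ group $P_1$ acts on the set of formal isomorphisms $E\cong\kappa_{\gamma_j}$ at $a_j$, which has $|Z(\gamma_j)|$ elements. By \eqref{eq:centralizer} one of them is fixed, and so it is defined over $L$.

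Let $A$ be the \'etale $L(z)$-algebra of rational functions on $E$, and let $A_0$ be the integral closure of $L[z]$ in $A$. For $f\in A_0$ let $M_f$ be the supremum of $|f|$ above the closed unit disc. At each point above $a_j$ we have an expansion
\begin{equation}\label{eq:puiseux}
f=\sum_{i\geq0}\beta_i\,(z-a_j)^{i/m},\qquad\beta_i\in L,\qquad|\beta_i|\,\rho^{i/m}\leq M_f,
\end{equation}
where $m$ is the order of $\gamma_j$. The bound holds because the isomorphism with $\kappa_{\gamma_j}$ converges on $|z-a_j|<\rho_j$, by Lemma \ref{lem:disc}(1).

\subsection{Taylor series}
The substitution $x\mapsto x+Y$ extends uniquely to a homomorphism of $K_1$-algebras $\theta=\sum\theta_\nu Y^\nu\colon L\to L[[Y]]$ with $\theta_0=\mathrm{id}$. The valuation ring $L^\circ$ is the strict henselization of a localization of $K_1^\circ[x]$, so it is formally \'etale over $K_1^\circ[x]$. Hence $\theta(L^\circ)\subset L^\circ[[Y]]$. Since $|L|=|K_1|$, this means that
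\begin{equation}\label{eq:theta}
|\theta_\nu(\beta)|\leq|\beta|\qquad(\beta\in L).
\end{equation}
There are unique extensions of $\theta$ to homomorphisms $\Theta,\Theta'\colon A\to A[[Y]]$ which are the identity modulo $Y$ and satisfy $\Theta(z)=z$ and $\Theta'(z)=z+Y$. We denote their coefficients by $\Theta_\nu$ and $\Theta'_\nu$. By uniqueness, the Hasse derivatives with respect to $z$ are
\begin{equation}\label{eq:hasse}
\partial_\nu=\sum_{i+j=\nu}(-1)^j\,\Theta'_i\,\Theta_j .
\end{equation}
For $s\in|K^\times|$, let $\|f\|_s$ be the maximum of $|f|$ at the points above $\eta_{x,s}$, and put
\[
r(s)=s\,(\rho/s)^{(D+1)/n}.
\]

\begin{lemma}\label{lem:taylor}
Let $f\in A_0$. If $s>\rho$ is sufficiently close to $\rho$, then $\|\Theta_\nu f\|_s$ and $\|\Theta'_\nu f\|_s$ are $O(r(s)^{-\nu})$ as $\nu\to\infty$.
\end{lemma}
\begin{proof}
Both $\Theta_\nu f$ and $\Theta_\nu'f$ are regular away from $S\cup\{\infty\}$, where $E$ is \'etale. At the remaining points they are computed termwise on local expansions, again by uniqueness.

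We first treat $\Theta$. At $\infty$, the framing identifies the local fields of $E$ with fields $L((t))$ such that $z\in K_0((t))$. Here $\Theta$ acts only on the coefficients, so the pole order of $\Theta_\nu f$ is bounded independently of $\nu$. At $a_j$ with $j\geq2$ it acts only on the coefficients in \eqref{eq:puiseux}. At a point $b\in\{x,b_1,\dots,b_D\}$ we have
\[
\Theta\big((z-b)^{i/m}\big)=(z-b)^{i/m}\Big(1-\frac{\theta(b)-b}{z-b}\Big)^{i/m}.
\]
(At the $b_j$ we first extend $\theta$ to a separable closure of $L$.) It follows that
\[
f_\nu=\Big((z-x)\prod_{j=1}^D(z-b_j)\Big)^\nu\,\Theta_\nu f
\]
lies in $A_0$, and that its poles above $\infty$ are at most those of $z^{(D+1)\nu+N}$, for a constant $N$. The coefficients $\binom{i/m}{l}$ lie in $\mathbb Z_p$, and $\theta(x)-x=Y$. So \eqref{eq:puiseux} and \eqref{eq:theta} show that $|f_\nu|\leq M_f$ above each of the $n$ discs $|z-a_j|<\rho$.

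The $l$th elementary symmetric function of the conjugates of $f_\nu$ is therefore a polynomial in $z$ of degree at most $l((D+1)\nu+N)$, which is bounded by $M_f^l$ on these discs. By Lemma \ref{lem:BW},
\[
s^\nu\,\|\Theta_\nu f\|_s=\|f_\nu\|_s\leq M_f\,(s/\rho)^{((D+1)\nu+N)/n}\qquad(\rho<s<1).
\]
This is the first estimate.

The homomorphism $\Theta'$ fixes $z-x$. So $\Theta'_\nu f$ has no poles above $|z-x|<1$, and $\|\Theta'_\nu f\|_\rho\leq M_f$ by \eqref{eq:puiseux} and \eqref{eq:theta}. Fix $s_0\in|K^\times|$ with $\rho<s_0<1$. On each component of $E$, the series $\Theta'f$ is a root, simple modulo $Y$, of a polynomial whose coefficients are convergent series in $Y$. By the implicit function theorem, $\|\Theta'_\nu f\|_{s_0}=O(c^\nu)$ for some $c\geq1$. As $\log\|\Theta_\nu'f\|_s$ is convex in $\log s$, we get
\[
\|\Theta'_\nu f\|_s=O(c^{\varepsilon\nu}),\qquad\varepsilon=\frac{\log(s/\rho)}{\log(s_0/\rho)}\qquad(\rho<s<s_0).
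\]
As $s\to\rho$ we have $c^\varepsilon\to1$, while $r(s)^{-1}\to\rho^{-1}>1$. This gives the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:divisible}]
Choose a basis of $A$ over $L(z)$ contained in $A_0$. Choose $s\in|K^\times|$ with $\rho<s<1$ such that Lemma \ref{lem:taylor} applies to every element of the basis, and put $r=r(s)\leq s$. As $A$ is \'etale, the norm $\|\cdot\|_s$ on $A_K=A\otimes_{L(z)}K(z)$ is equivalent to the maximum of the norms of the coordinates in this basis.

On $L[z]$ the operators $\Theta_\nu$ and $\Theta'_\nu$ have norm at most $s^{-\nu}$, as one sees from \eqref{eq:theta} by expanding in powers of $z-x$. Inverting power series gives the same bound on $L(z)$. Likewise, $\partial_\nu$ has norm at most $s^{-\nu}$ on $K(z)$. By the Leibniz rule and Lemma \ref{lem:taylor}, the operators $\Theta_\nu$ and $\Theta'_\nu$ have norm $O(r^{-\nu})$ on $A$. By \eqref{eq:hasse} so does $\partial_\nu$. Using the Leibniz rule once more, we find a constant $c$ with
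\[
\|\partial_\nu f\|_s\leq c\,r^{-\nu}\|f\|_s\qquad(f\in A_K,\ \nu\ge0).
\]

Let $y$ be a point above $\eta_{x,s}$. For $0<r'<r$, the seminorm $f\mapsto\max_\nu|(\partial_\nu f)(y)|\,r'^{\,\nu}$ on $A_K$ is multiplicative and is bounded by $c\|f\|_s$. Applying this to the powers of $f$ shows that it is bounded by $\|f\|_s$. Letting $r'\to r$, we obtain
\[
|(df/dz)(y)|\leq\|f\|_s/r\qquad(f\in A_K).
\]
By weak approximation there is an $f$ with $\|f\|_s=1$ whose reduction at $y$ is a separating variable. Then \eqref{eq:d}, in the coordinate $z-x$, gives
\[
d_E(\eta_{x,s})\leq\log(s/r)=\frac{D+1}{n}\log(s/\rho).
\]
Together with \eqref{eq:lower} this shows that $n\leq(D+1)|\Gamma|$.
\end{proof}

\end{document}
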